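\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\Own}{\mathrm{Own}}
\newcommand{\Near}{\mathrm{Near}}
\newcommand{\Pred}{\mathrm{Pred}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}

\title{Approximating $k$-Connected Directed Steiner Tree\\
in General Digraphs for Every Fixed $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-connected directed Steiner tree problem ($k$-DST) asks for a cheapest
subgraph with $k$ arc-disjoint paths from a root to each of $h$ terminals.
Laekhanukit gave an $O(Dk^{D-1}\log n)$-approximation for instances that have an
optimal solution whose paths have at most $D$ arcs. Grandoni and Laekhanukit
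removed the depth assumption for $k=2$. For $k\ge3$, no non-trivial approximation
was known in general digraphs.

We remove the depth assumption for every fixed $k$. We give a polynomial-time
$O(h^{\varepsilon}\log^3 n)$-approximation for every fixed $\varepsilon>0$, and a
polylogarithmic approximation in quasi-polynomial time. We also give a
deterministic polynomial-time reduction from $k$-DST to ordinary directed Steiner
tree that loses only a polylogarithmic factor.
\end{abstract}

\section{Introduction}

An instance of $k$-DST consists of a digraph $G=(V,E)$ with nonnegative arc costs
$c$, a root $r$, and a set $T\subseteq V\setminus\{r\}$ of $h$ terminals. Cycles
and parallel arcs are allowed. The goal is to find a cheapest arc set that
contains $k$ arc-disjoint $r$--$t$ paths for each $t\in T$. The case $k=1$ is the
directed Steiner tree problem (DST).

We write $n=|V|+|E|$ and denote the optimum by $\opt$. We assume that the instance
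is feasible, so $k\le n$. We also assume $h\ge2$, since $h=1$ is a minimum-cost
flow problem. Running times omit a factor polynomial in the bit length of the costs.

\subsection{Previous results}

DST has an $O(h^\varepsilon)$-approximation in polynomial time
\cite{Zel97,Cha99} and an $O(\log^2h/\log\log h)$-approximation in
quasi-polynomial time \cite{GLL19,GN20}. For $k$-DST, the union of $h$
minimum-cost flows is a trivial $h$-approximation. The following is known beyond that.
\begin{itemize}
\item Laekhanukit \cite{Lae16} gave an $O(Dk^{D-1}\log n)$-approximation in time
$n^{O(D)}$ for \emph{$D$-shallow} instances. These have an optimal solution in which
each terminal has $k$ arc-disjoint paths of at most $D$ arcs each.
\item For $k=2$ in general digraphs, Grandoni and Laekhanukit \cite{GL17} gave an
$O(\ell^3\log\ell\cdot h^{2/\ell}\log n)$-approximation in time $n^{O(\ell)}$.
They decompose an optimal solution into two divergent arborescences. As they point
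out, the corresponding decomposition does not exist for $k\ge3$.
\item There are algorithms for quasi-bipartite digraphs \cite{CLWZ20,Nut21}, and
for instances with few non-terminals in which the terminals are sinks \cite{CKN24}.
\item Liao, Chen, Laekhanukit and Zhang \cite{LCLZ22} proved hardness factors
$\Omega(2^{k/2}/k)$ and, for large $k$, $\Omega(h/\log h)$, assuming
$\mathsf{NP}\ne\mathsf{ZPP}$.
\end{itemize}
As recorded in \cite{LCLZ22}, no non-trivial approximation was known for any
$k\ge3$ in general digraphs. To our knowledge this has remained so, even for
$k=3$ and quasi-polynomial time.

\subsection{New results}

Throughout, let $L=1+\lfloor\log_2h\rfloor$.

\begin{theorem}\label{thm:main}
For $k\ge2$ there is $C_k=2^{O(k^3\log k)}$ such that the following hold for
$k$-DST in arbitrary digraphs.
\begin{enumerate}
\item[(a)] There is a deterministic algorithm that runs in time $n^{O(k^3)}$ and
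calls a DST oracle. If every call returns an $\alpha$-approximate solution, the
algorithm returns a feasible solution of cost at most
\[ \alpha\cdot C_k\,L^{(k-1)^2}\log^2n\cdot\opt . \]
\item[(b)] For every integer $\ell\ge1$, a randomized algorithm with running time
$n^{O(\ell+k^3)}$ returns a feasible solution of expected cost at most
\[ C_k\,L^{(k-1)^2}\,\ell^2h^{1/\ell}\log^3n\cdot\opt . \]
\end{enumerate}
\end{theorem}

The parameter $\ell$ is chosen freely and imposes no condition on the instance.
Taking $\ell=\lceil2/\varepsilon\rceil$ or $\ell=L$ gives the following.

\begin{corollary}
For all fixed $k$ and $\varepsilon>0$, $k$-DST has a polynomial-time
$O(h^\varepsilon\log^3n)$-approximation. It also has an
$O\bigl((\log h)^{(k-1)^2+2}\log^3n\bigr)$-approximation in time $n^{O(\log h)}$.
\end{corollary}

Thus, for fixed $k$, we remove both the shallowness hypothesis of \cite{Lae16} and
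the exponential dependence on the depth. For example, at depth $D=\Theta(\log n)$
the ratio of \cite{Lae16} is $n^{\Theta(1)}$, while ours is polylogarithmic in the
same time $n^{O(\log n)}$. Some exponential dependence on $k$ is necessary by
\cite{LCLZ22}. We do not improve the ratio of \cite{Lae16} at constant depth, or
the logarithmic factors of \cite{GL17} for $k=2$.

\subsection{Method}

We raise the connectivity of a partial solution $H$ one unit at a time. To do so,
we must add an arc entering each minimum root--terminal cut of $H$. A path that
crosses such a cut is useless if it crosses on an arc of $H$. On the other hand,
we cannot forbid all arcs of $H$, because the optimum may need them.

In Section~\ref{sec:partition} we partition the minimum cuts into polylogarithmically
many classes, and for each class we forbid only its own cut arcs. Within a class,
the ends of forbidden arcs that lie behind any one cut are covered by $O(k^2)$
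trails. In Section~\ref{sec:demands} this lets us replace exponentially many cut
constraints by polynomially many demands of the form ``connect the set $A$ to the
set $W$''. General demands of this form include directed Steiner forest. However,
Section~\ref{sec:forest} shows that our demands can be served by separately paid
arborescences at only a logarithmic loss. This yields a DST instance.

Several ingredients are borrowed. The branching in Section~\ref{sec:local} is the
one used to enumerate important separators \cite{Marx06,CLL09}. The random coloring
is in the spirit of the sampling of important separators by Marx and Razgon
\cite{MR14}. Trees whose nodes are paths are used in \cite{Lae16}, and heavy paths
come from \cite{ST83}. Replacing cuts by a bounded number of set pairs also appears
in work on undirected group connectivity \cite{CLLZ22}. Section~\ref{sec:forest}
uses backwards analysis \cite{Sei93}, in the manner of Cohen's least-element lists
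\cite{Coh97}.

\section{Preliminaries}

Besides basic flow theory, we use three published results.

\begin{fact}[Fault-tolerant reachability \cite{BCR18}]\label{fact:bcr}
Let $a\ge1$. Every digraph with $N$ vertices and a source $r$ has a subgraph with
at most $2^aN$ arcs such that, after the deletion of any at most $a$ arcs, the same
vertices are reachable from $r$ in the digraph and in the subgraph.
\end{fact}

\begin{fact}[Height reduction \cite{Zel97,HRZ01}]\label{fact:height}
Let $\Theta$ be an arborescence with nonnegative costs and at most $h$ specified
vertices, and let $\ell\ge1$. The metric closure of $\Theta$ contains an
arborescence with the same root and depth at most $\ell$ that reaches the specified
vertices and costs $O(\ell h^{1/\ell})$ times the cost of $\Theta$.
\end{fact}

\begin{fact}[Group Steiner tree on trees \cite{GKR00}]\label{fact:gkr}
Given a rooted tree of height $\ell$ with nonnegative edge costs and $N$ nonempty
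groups of nodes, a randomized polynomial-time algorithm finds a rooted subtree that
meets every group and has expected cost $O(\ell\log(2N))$ times the minimum.
\end{fact}

This is the bounded-height form also used in \cite{Lae16}. One round of the
rounding of \cite{GKR00} has expected cost at most the LP value and reaches each
group with probability $\Omega(1/\ell)$. After $O(\ell\log(2N))$ rounds, any
remaining groups are joined by cheapest paths.

\paragraph{The augmentation step.}
Delete all loops and all arcs entering $r$. Until Section~\ref{sec:alg}, fix
$1\le\lambda<k$ and an arc set $H\subseteq E$ that contains $\lambda$ arc-disjoint
$r$--$t$ paths for each terminal $t$. Terminals that already have $\lambda+1$ such
paths are ignored during this step. We identify arc sets with spanning subgraphs,
and write $[\lambda]=\{1,\dots,\lambda\}$.

For $X\subseteq V$, let $\delta(X)$ be the set of arcs \emph{of $H$} that enter $X$,
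and let $d(X)=|\delta(X)|$. The function $d$ is submodular. A \emph{trail} is a
directed walk with no repeated arc. For arcs $g,f$ occurring in this order on a
trail $P$, we write $P[g,f]$ for the subtrail with first arc $g$ and last arc $f$;
we allow $g=f$. We often use the following counting observation.
\begin{quote}
$(\ast)$ Suppose $r\notin X$, and $d(X)$ arc-disjoint trails of $H$ start at $r$ and
end in $X$. Then each of them enters $X$ exactly once and never leaves it, and
together they use all of $\delta(X)$.
\end{quote}
For nonempty $S\subseteq V\setminus\{r\}$, let
\[ \kappa(S)=\min\{d(X):S\subseteq X\subseteq V\setminus\{r\}\}. \]
By submodularity the minimizers are closed under union. Let $M(S)$ be the largest
one. It can be found by a maximum-flow computation.

\paragraph{Canonical flows.}
An \emph{$S$-flow} is a family of $\kappa(S)$ arc-disjoint trails of $H$ that start
at $r$ and end in $S$. One exists by Menger's theorem.

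Assign distinct powers of two as weights $w$ to the arcs leaving $r$ and to the
\emph{transitions}, that is, the pairs $(e,e')$ of arcs in which the head of $e$ is
the tail of $e'$. A trail $e_1\cdots e_p$ from $r$ has weight
$w(e_1)+\sum_{i<p}w(e_i,e_{i+1})$. A family of arc-disjoint trails from $r$ is
determined by its total weight. Hence there is a unique $S$-flow $\Phi(S)$ of
minimum weight. It can be computed in polynomial time as a minimum-cost flow in the
line digraph with unit node capacities; the weights have $O(n^2)$ bits.

For a terminal $t$, write $\Phi(t)=\Phi(\{t\})$ and number its trails
$1,\dots,\lambda$.

\paragraph{Scenarios.}
A \emph{scenario} is a pair $\omega=(t,F)$, where $t$ is a terminal, $F\subseteq H$,
$|F|=\lambda$, and $t$ is not reachable from $r$ in $H\setminus F$. There are at most
$n^{\lambda+1}$ scenarios. Let $U_F$ be the set of vertices not reachable from $r$
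in $H\setminus F$. Since $\delta(U_F)\subseteq F$ and $t\in U_F$, we have
$\delta(U_F)=F$.

By $(\ast)$, trail $i$ of $\Phi(t)$ contains exactly one arc $f_i$ of $F$ and stays
in $U_F$ afterwards. Let $P_i$ be the prefix of this trail that ends with $f_i$.
We call $P_1,\dots,P_\lambda$ the \emph{prefixes} of $\omega$.

\section{Partitioning the minimum cuts}\label{sec:partition}

For a set $\cC$ of scenarios, let $Z(\cC)=\bigcup_{(t,F)\in\cC}F$, and let $B(\cC)$
be the set of heads and tails of arcs in $Z(\cC)$. Call $\cC$ \emph{thin} if, for
every $(t,F)\in\cC$, the set $B(\cC)\cap U_F$ is covered by at most $\lambda^2$
trails of $H$ that start at $r$.

\begin{theorem}\label{thm:partition}
In deterministic time $n^{O(\lambda)}$, the scenarios can be partitioned into
\[ K_\lambda=O\bigl(\lambda\,(4\lambda^3\lambda!\,L)^{\lambda^2}\log n\bigr) \]
thin classes.
\end{theorem}

\subsection{The cuts in front of a vertex}\label{sec:local}

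For $v\ne r$ with $1\le\kappa(\{v\})\le\lambda$, define a family $\cS(v)$ as follows.
Start with $\{v\}$. Whenever $S\in\cS(v)$ and $x\ne r$ is the tail of an arc of
$\delta(M(S))$, add the set $S\cup\{x\}$, provided that $\kappa(S\cup\{x\})\le\lambda$.
For all other vertices $v$, let $\cS(v)=\emptyset$.

Since $x\notin M(S)$, each step strictly increases $\kappa$. A set with $\kappa=j$
has at most $j$ children, and none if $j=\lambda$. Hence
\[ |\cS(v)|\le\sum_{j=0}^{\lambda-1}j!\le\lambda!. \]

The next lemma says that, near $v$, every scenario that cuts off $v$ follows one of
these few canonical flows.

\begin{lemma}\label{lem:local}
Let $(t,F)$ be a scenario with prefixes $P_1,\dots,P_\lambda$, and let $v\in U_F$ be
reachable from $r$ in $H$. There are $S\in\cS(v)$ and $I\subseteq[\lambda]$ with
$|I|=\kappa(S)$ such that the following hold for $M=M(S)$.
\begin{enumerate}
\item[(i)] For $i\in I$, the prefix $P_i$ enters $M$ exactly once, by an arc $g_i$,
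and never leaves $M$. The other prefixes do not meet $M$. Moreover,
$\delta(M)=\{g_i:i\in I\}$.
\item[(ii)] For $i\in I$, the trail $P_i[g_i,f_i]$ is a subtrail of a trail of $\Phi(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $U=U_F$. Every nonempty subset of $U$ has $\kappa\le\lambda$. Start with
$S=\{v\}$. While some arc of $\delta(M(S))$ has its tail in $U$, add that tail to
$S$. This ends with a set $S\in\cS(v)$ such that $S\subseteq U$ and no arc of
$\delta(M)$ has its tail in $U$, where $M=M(S)$.

Put $Y=U\cap M$. An arc that enters $Y$ from a vertex of $U$ would enter $M$, which
is excluded. So $\delta(Y)\subseteq\delta(U)=F$. The set $U\cup M$ contains $t$ and
not $r$, so $d(U\cup M)\ge\lambda$. By submodularity,
\[ \kappa(S)\le d(Y)\le d(U)+d(M)-d(U\cup M)\le d(M)=\kappa(S). \]
Let $I=\{i:f_i\in\delta(Y)\}$. Then $|I|=d(Y)=d(M)$, and the prefixes $P_i$ with
$i\in I$ end in $M$. Applying $(\ast)$ to them gives (i).

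By $(\ast)$ again, each trail of $\Phi(S)$ enters each of $M$ and $Y$ exactly once
and leaves neither. Let $\mathcal A$ consist of the segments of these trails from
their arc in $\delta(M)$ to their arc in $\delta(Y)$, inclusive. Let
$\mathcal A'=\{P_i[g_i,f_i]:i\in I\}$. Both families consist of arc-disjoint trails
whose first arcs form $\delta(M)$, whose last arcs form $\delta(Y)$, and whose
internal vertices lie in $M\setminus U$. Their one-arc segments are the same, namely
the arcs of $\delta(M)\cap\delta(Y)$. Every arc of a longer segment has an end in
$M\setminus U$.

No arc of $\Phi(S)$ outside $\mathcal A$ has an end in $M\setminus U$, because such
an arc lies entirely outside $M$ or entirely inside $Y$. Likewise, no arc of
$\Phi(t)$ outside $\mathcal A'$ has an end in $M\setminus U$, because such an arc
lies entirely outside $M$ or entirely inside $U$.

We can therefore replace $\mathcal A$ by $\mathcal A'$ in $\Phi(S)$, gluing along the
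arcs of $\delta(M)$ and $\delta(Y)$, and obtain an $S$-flow. In the same way we can
replace $\mathcal A'$ by $\mathcal A$ in $\Phi(t)$ and obtain a $\{t\}$-flow. Only
transitions inside the segments change. If $\mathcal A\ne\mathcal A'$, the two
families have different sets of transitions, and so different total transition
weights. One of the two replacements would then decrease the weight of a canonical
flow. Hence $\mathcal A=\mathcal A'$, which proves (ii).
\end{proof}

As $v$ varies, only few arcs can play the role of $g_i$.

\begin{lemma}\label{lem:gamma}
For every scenario $\omega$ and every $i\in[\lambda]$, one can compute in polynomial
time a set $\Gamma_i(\omega)$ of at most $\lambda$ arcs of $P_i$ with the following
property. In every application of Lemma~\ref{lem:local} to $\omega$ with $i\in I$,
we have $g_i\in\Gamma_i(\omega)$.
\end{lemma}

\begin{proof}
Reverse the arcs of $P_1,\dots,P_\lambda$ in $H$. Call $N\subseteq V\setminus\{r\}$
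\emph{saturated} if no arc of the resulting digraph enters $N$. Equivalently, every
arc of $\delta(N)$ lies on a prefix and no prefix leaves $N$. Saturated sets are
closed under union and intersection. If $N$ is saturated, $d(N)$ is the number of
prefixes that meet $N$.

Let $N_0$ be the largest saturated set. For $j\in[\lambda]$, let $N_j$ be the largest
saturated set that does not meet $P_j$. Each of these possibly empty sets is found
by one graph search. Let $\Gamma_i(\omega)$ consist of the arcs by which $P_i$ enters
the sets $N_j$ with $j\in\{0,\dots,\lambda\}\setminus\{i\}$. There is at most one arc
for each $j$, so $|\Gamma_i(\omega)|\le\lambda$.

Take $S,M,I$ from Lemma~\ref{lem:local}. By (i), $M$ is saturated and
\[ M\subseteq N:=N_0\cap\bigcap_{j\in[\lambda]\setminus I}N_j. \]
The saturated set $N$ is met exactly by the prefixes with indices in $I$. So
$d(N)=|I|=\kappa(S)$, and the maximality of $M$ gives $N=M$. For $i\in I$, the
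prefix $P_i$ enters each set in this intersection once and leaves none of them.
Thus $g_i$ is the last of these entry arcs, and it belongs to $\Gamma_i(\omega)$.
\end{proof}

\subsection{Spines}

For an arc $g$ used by some flow $\Phi(t)$, define a rooted tree $\cT_g$. Its nodes
are the trails with first arc $g$ that occur as a subtrail of a trail of some
$\Phi(t)$, where $t$ is a terminal. The parent of a node is obtained by deleting its
last arc. Each terminal has at most one trail through $g$, so $\cT_g$ has at most $h$
leaves. Different trees have no node in common.

At each non-leaf node, keep only the edge to one child with the largest number of
leaves below it. This partitions the nodes into downward paths, which we call
\emph{spines}. Descending along an edge that was not kept at least halves the number
of leaves. So a path from the root of $\cT_g$ meets at most $L$ spines.

For each spine $\sigma$, fix a trail $Q_\sigma$ of some $\Phi(t)$ that contains the
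deepest node of $\sigma$ as a subtrail. Then $Q_\sigma$ starts at $r$ and contains
every node of $\sigma$ as a subtrail.

We associate spines with scenarios and with vertices.
\begin{itemize}
\item For a scenario $\omega$, let $\Own_i(\omega)$ consist of the spines containing
the nodes $P_i[g,f_i]$ with $g\in\Gamma_i(\omega)$. These spines lie in trees $\cT_g$
with $g$ on $P_i$, so the sets $\Own_i(\omega)$ are pairwise disjoint. Their union
$\Own(\omega)$ has at most $\lambda^2$ elements.
\item For a vertex $v$, consider each $S\in\cS(v)$ and each trail $R$ of $\Phi(S)$.
Let $g$ be the arc by which $R$ enters $M(S)$. The nodes of $\cT_g$ that are
subtrails of $R$ form a path from the root of $\cT_g$, if this tree is defined. Put
all spines that meet this path into $\Near(v)$. Then
$|\Near(v)|\le\lambda\cdot\lambda!\cdot L$.
\end{itemize}

Lemmas~\ref{lem:local} and~\ref{lem:gamma} now give the following, where $\sigma_j$
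is the spine containing $P_j[g_j,f_j]$.

\begin{corollary}\label{cor:spines}
Let $\omega=(t,F)$ be a scenario, and let $v\in U_F$ be reachable from $r$ in $H$.
There are a set $M$ with $v\in M$ and $r\notin M$, and a set $I\subseteq[\lambda]$,
such that $\delta(M)=\{g_j:j\in I\}$ and, for each $j\in I$, some spine $\sigma_j$ of
$\cT_{g_j}$ belongs to $\Own_j(\omega)\cap\Near(v)$.
\end{corollary}

\subsection{Proof of Theorem~\ref{thm:partition}}

For $\omega=(t,F)$, let $\Near(\omega)$ be the union of $\Near(v)$ over the at most
$2\lambda$ ends $v$ of arcs of $F$. Its size is at most
$\Delta:=2\lambda^2\lambda!\,L$. A coloring of the spines with colors
$0,1,\dots,\lambda$ \emph{selects} $\omega$ if
\begin{itemize}
\item for each $i\in[\lambda]$, every spine in $\Own_i(\omega)$ has color $i$, and
\item every spine in $\Near(\omega)\setminus\Own(\omega)$ has color $0$.
\end{itemize}

\begin{lemma}\label{lem:thin}
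Any set of scenarios selected by the same coloring is thin.
\end{lemma}

\begin{proof}
Let $\omega=(t,F)$ and $\omega'=(t',F')$ be selected; they may be equal. Denote the
prefixes of $\omega'$ by $P'_j$ and their last arcs by $f'_j$. Suppose that an end
$v$ of $f'_i$ lies in $U_F$. It suffices to show that $v$ lies on $Q_\sigma$ for some
$\sigma\in\Own(\omega)$.

The vertex $v$ is on $P'_i$, so it is reachable from $r$ in $H$. Apply
Corollary~\ref{cor:spines} to $\omega$ and $v$. For each $j\in I$, the spine
$\sigma_j$ has color $j$, because $\omega$ is selected. It also belongs to
$\Near(v)\subseteq\Near(\omega')$. Because $\omega'$ is selected, it follows that
$\sigma_j\in\Own_j(\omega')$. As $\sigma_j$ is a spine of $\cT_{g_j}$, the arc $g_j$
lies on $P'_j$. This holds for every $j\in I$.

The trail $P'_i$ starts outside $M$ and visits $v\in M$. It therefore uses some arc
$g_j$ with $j\in I$. The prefixes of $\omega'$ are arc-disjoint, so $j=i$. Thus
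$i\in I$ and $\sigma_i\in\Own_i(\omega)\cap\Own_i(\omega')$. In particular,
$\sigma_i$ contains a node whose last arc is $f'_i$. Hence $v$ lies on $Q_{\sigma_i}$.
\end{proof}

Color the spines independently. Give each nonzero color probability
$q=1/(2\lambda\Delta)$, and give color $0$ the remaining probability. A fixed
scenario is selected with probability at least
\[ q^{\lambda^2}(1-\lambda q)^{\Delta}\ \ge\ \tfrac12q^{\lambda^2}
   \ =\ \tfrac12(4\lambda^3\lambda!\,L)^{-\lambda^2}\ =:\ p. \]
Given the colors of some spines, the conditional probability that a scenario is
selected is an explicit product. By the method of conditional expectations, we can
therefore find a coloring that selects at least a $p$ fraction of any given set of
scenarios. Make the selected scenarios a class, remove them, and repeat. This gives
at most $1+p^{-1}\ln(n^{\lambda+1})$ classes, each of them thin by
Lemma~\ref{lem:thin}.

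There are polynomially many spines, $|\cS(v)|\le\lambda!\le n^\lambda$, and each
iteration removes at least one scenario. So the running time is $n^{O(\lambda)}$.
\qed

\section{From cuts to path demands}\label{sec:demands}

In this section and the next, fix a thin class $\cC$, and write $Z=Z(\cC)$ and
$B=B(\cC)$. For each $(t,F)\in\cC$ and each $Y\subseteq U_F$ with $|Y|\le\lambda^3$,
create a \emph{demand} $(A,W)$, where
\begin{align*}
W&=\{v\in V: v\text{ can reach }Y\cup\{t\}\text{ in }H\setminus F\},\\
A&=(V\setminus U_F)\cup(B\setminus W).
\end{align*}
There are $n^{O(\lambda^3)}$ demands. We have $t\in W\subseteq U_F$ and
$\delta(W)\subseteq F$, so
\begin{equation}\label{eq:W}
\delta(W)=F.
\end{equation}
An arc set \emph{satisfies} the demand if it contains a path from a vertex of $A$ to
a vertex of $W$.

\begin{lemma}\label{lem:sound}
Suppose that $J\subseteq E\setminus Z$ satisfies all demands. Let $(t,F)\in\cC$, and
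let $X$ be any set with $t\in X$, $r\notin X$ and $\delta(X)=F$. Then an arc of
$J\setminus H$ enters $X$.
\end{lemma}

\begin{proof}
We have $X\subseteq U_F$. By thinness, $B\cap X$ is covered by at most $\lambda^2$
trails of $H$ from $r$. Each of them enters $X$ at most $\lambda$ times. So $B\cap X$
is covered by at most $\lambda^3$ trails, possibly single vertices, that lie entirely
in $X$. These trails use no arc of $F$. Let $Y$ be the set of their last vertices,
and let $(A,W)$ be the demand created for $(t,F)$ and $Y$.

By construction, $B\cap X\subseteq W$. Together with $X\subseteq U_F$, this gives
$A\cap X=\emptyset$. Also $W\subseteq X$, because no arc of $H\setminus F$ enters
$X$. Thus an $A$--$W$ path in $J$ has an arc that enters $X$. This arc is not in $F$,
since $F\subseteq Z$. Hence it is not in $H$.
\end{proof}

We next show that an optimal solution satisfies all demands without using $Z$. Let
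$E^*$ be an optimal solution of $k$-DST, and put
\[ G^\circ=(H\cup E^*)\setminus Z. \]
For each terminal $t$, the graph $H\cup E^*$ has $\lambda+1$ arc-disjoint $r$--$t$
paths. So there is a simple augmenting $r$--$t$ path $\Pi_t$ in the digraph obtained
from $H\cup E^*$ by reversing the arcs of $\Phi(t)$. Call a vertex of $\Pi_t$
\emph{marked} if it belongs to $B$ or lies on $\Phi(t)$.

\begin{lemma}\label{lem:complete}
Let $(A,W)$ be a demand of the scenario $(t,F)$. There is a marked vertex $b$ of
$\Pi_t$ that is reachable from $A$ in $G^\circ$, such that $b$ and all later marked
vertices of $\Pi_t$ belong to $W$.
\end{lemma}

\begin{proof}
Both $r\notin W$ and $t\in W$ are marked. Let $a$ be the last marked vertex outside
$W$, and let $b$ be the next marked vertex. All marked vertices from $b$ on are in
$W$. By \eqref{eq:W} and $(\ast)$, each trail of $\Phi(t)$ enters $W$ by its arc of
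$F$ and never leaves $W$.

If $a\in B$, then $a\in B\setminus W$. Otherwise $a$ lies on a trail of $\Phi(t)$
before its arc of $F$, so $a\notin U_F$. In both cases $a\in A$.

Suppose that the part of $\Pi_t$ from $a$ to $b$ uses a reversed arc or an arc of
$Z$. Both ends of such an arc are marked, so it goes from $a$ to $b$ and enters $W$.
It cannot be a reversed arc, because no arc of $\Phi(t)$ leaves $W$. So it is an
unreversed arc of $Z\subseteq H$, and it belongs to $\delta(W)=F$. But all arcs of
$F$ lie on $\Phi(t)$ and were reversed, a contradiction. Hence this part of $\Pi_t$
is a path in $G^\circ$.
\end{proof}

\section{Serving the demands by arborescences}\label{sec:forest}

Different demands have different source sets $A$. We first show that these sets
form a restricted set system.

\begin{lemma}\label{lem:anti}
Let $a\ge1$ and $b\ge0$. Let $u_1,\dots,u_q$ be vertices, not necessarily distinct,
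and let $F_1,\dots,F_q\subseteq H$ have size at most $a$. Suppose that, for each $i$,
the root reaches $u_i$ in $H\setminus F_i$, and reaches $u_j$ in $H\setminus F_i$ for
at most $b$ indices $j\ne i$. Then $q\le2^{a+b}$.
\end{lemma}

\begin{proof}
By subdividing arcs we may assume that $H$ has no parallel arcs. Add new vertices
$z_1,\dots,z_q$ with arcs $u_jz_j$. Add further vertices $y_1,\dots,y_N$, with an arc
from every $z_j$ to every $y_l$.

For each $i$, delete $F_i$ and the at most $b$ arcs $u_jz_j$ for which $j\ne i$ and
$u_j$ is still reachable. Then $z_i$ is the only reachable vertex among
$z_1,\dots,z_q$. So the subgraph of Fact~\ref{fact:bcr} for $a+b$ deletions contains
all $qN$ arcs $z_iy_l$. Therefore $qN\le2^{a+b}(N+n_0)$, where $n_0$ does not depend
on $N$. Let $N\to\infty$.
\end{proof}

Call $S\subseteq V$ \emph{isolable} if, for every $s\in S$, some demand $(A,W)$ has
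$A\cap S=\{s\}$.

\begin{lemma}\label{lem:isolable}
Every isolable set has size at most $\beta:=2^\lambda+1+\lambda^2(4^\lambda+1)$.
\end{lemma}

\begin{proof}
For each $s\in S$, fix a demand $(A_s,W_s)$ with $A_s\cap S=\{s\}$, and let $F_s$ be
the arc set of its scenario. By the definition of $A_s$,
\begin{equation}\label{eq:iso}
S\setminus\{s\}\subseteq U_{F_s}
\qquad\text{and}\qquad
(S\setminus\{s\})\cap B\subseteq W_s .
\end{equation}
Let $S_1=\{s\in S:s\notin U_{F_s}\}$. Lemma~\ref{lem:anti} with $a=\lambda$ and $b=0$
gives $|S_1|\le2^\lambda$.

Every $s\in S_2:=S\setminus S_1$ lies in $B\setminus W_s$. If $S_2$ is nonempty, fix
$s_0\in S_2$. By \eqref{eq:iso}, $S_2\setminus\{s_0\}\subseteq B\cap U_{F_{s_0}}$,
and by thinness this set is covered by $\lambda^2$ trails of $H$. It remains to show
that a trail $Q$ of $H$ visits at most $4^\lambda+1$ elements of $S_2$.

List these elements as $s_1,\dots,s_p$ in the order of their first visits, and write
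$W_j,F_j$ for $W_{s_j},F_{s_j}$. For $j<p$, let $Q_j$ be the part of $Q$ between the
first visits of $s_j$ and $s_{j+1}$. These parts are arc-disjoint. Since
$s_j\notin W_j$ and $s_{j+1}\in W_j$, the part $Q_j$ contains an arc of
$\delta(W_j)=F_j$. Let $u_j$ be its tail. As $F_j=\delta(U_{F_j})$, the root reaches
$u_j$ in $H\setminus F_j$.

Fix $i<p$. Suppose that $j<p$, that $j\ne i-1$, and that the root reaches $u_j$ in
$H\setminus F_i$. Then $u_j\notin W_i$, whereas $s_{j+1}\in W_i$ by \eqref{eq:iso}.
So $Q_j$ contains an arc of $F_i$. This happens for at most $\lambda$ indices $j$,
one of which is $i$. Allowing also for $j=i-1$, the root reaches $u_j$ in
$H\setminus F_i$ for at most $\lambda$ indices $j\ne i$. Lemma~\ref{lem:anti} with
$a=b=\lambda$ gives $p-1\le4^\lambda$.
\end{proof}

Let $c'(e)=0$ for $e\in H$, and $c'(e)=c(e)$ otherwise. Then $c'(G^\circ)\le\opt$.

\begin{lemma}\label{lem:forest}
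There are arborescences $\Theta_s\subseteq E\setminus Z$, one rooted at each
$s\in V$, and sets $T_s\subseteq V(\Theta_s)$ with $|T_s|\le h$, such that
\begin{enumerate}
\item[(i)] $\sum_{s\in V}c'(\Theta_s)\le\beta(1+\ln n)\,\opt$;
\item[(ii)] for every demand $(A,W)$ there is $s\in A$ with $T_s\cap W\ne\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pred(u)$ be the set of vertices that can reach $u$ in $G^\circ$, including $u$.
Order $V$ uniformly at random. Call $s$ a \emph{leader} of $u$ if $s$ is the first
vertex of $A\cap\Pred(u)$ for some demand $(A,W)$.

Fix $u$, and condition on the set $S$ of the first $j$ elements of $\Pred(u)$. The
$j$th element is uniformly distributed in $S$. It is a leader of $u$ exactly when it
belongs to
\[ S'=\{s\in S: A\cap S=\{s\}\text{ for some demand }(A,W)\}. \]
The set $S'$ is isolable, so $|S'|\le\beta$ by Lemma~\ref{lem:isolable}. Hence the
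$j$th element is a leader with probability at most $\beta/j$. The expected number of
leaders of $u$ is thus at most $\beta(1+\ln n)$.

Let $V_s$ be the set of vertices that have $s$ as a leader. Suppose that $u\in V_s$
and that $u'$ lies on an $s$--$u$ path in $G^\circ$. Then
$s\in\Pred(u')\subseteq\Pred(u)$, so the same demand shows that $u'\in V_s$.
Therefore, if $V_s\ne\emptyset$, the graph $G^\circ$ contains an arborescence
$\Theta_s$ with root $s$ and vertex set $V_s$. If $V_s=\emptyset$, let $\Theta_s$ be
the single vertex $s$.

An arc with head $u$ can belong to $\Theta_s$ only if $s$ is a leader of $u$. So the
expected total cost is at most $\beta(1+\ln n)\,c'(G^\circ)$. Fix an order for which
(i) holds.

For each terminal $t$, put into $T_s$ the last marked vertex of $\Pi_t$ that belongs
to $V_s$, if there is one. Then $|T_s|\le h$. Given a demand $(A,W)$ of a scenario
$(t,F)$, take $b$ from Lemma~\ref{lem:complete}. Let $s$ be the first vertex of the
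nonempty set $A\cap\Pred(b)$. Then $b\in V_s$. So the vertex put into $T_s$ for $t$
is $b$ or a later marked vertex of $\Pi_t$, and it lies in $W$. This proves (ii).
\end{proof}

\section{The algorithms}\label{sec:alg}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $H=\emptyset$ and perform steps $\lambda=0,\dots,k-1$. In a step with
$\lambda\ge1$, compute the partition of Theorem~\ref{thm:partition}. For each class,
list its demands and find a set $J\subseteq E\setminus Z$ that satisfies them, as
described below. Then add all these sets $J$ to $H$.

In step $0$ there is a single class, with $Z=\emptyset$ and the demands
$(\{r\},\{t\})$ for $t\in T$. The conclusion of Lemma~\ref{lem:forest} holds for it
with total cost at most $\opt$, by taking one arborescence inside $E^*$.

\emph{Feasibility.} Step $0$ makes every terminal reachable. At the start of step
$\lambda\ge1$, let $X\subseteq V\setminus\{r\}$ contain a terminal $t$ and have
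$d(X)=\lambda$. Then $(t,\delta(X))$ is a scenario and belongs to some class. By
Lemma~\ref{lem:sound}, the step adds a new arc entering $X$. By Menger's theorem,
every terminal then has $\lambda+1$ arc-disjoint paths from $r$.

\emph{Finding $J$ in part (a).} Build a DST instance with a new root $\rho$. For each
$s\in V$, take a separate copy $G_s$ of $(V,E\setminus Z)$ with costs $c'$, and add a
zero-cost arc from $\rho$ to the vertex $s$ of $G_s$. For each demand $(A,W)$, add a
terminal. It has a zero-cost arc from the vertex $w$ of $G_s$ for all $s\in A$ and
$w\in W$, and no outgoing arc.

This instance has size $n^{O(k^3)}$. By Lemma~\ref{lem:forest}, its optimum is at
most $\beta(1+\ln n)\opt$. A path from $\rho$ to the terminal of $(A,W)$ runs through
a single copy $G_s$, from $s\in A$ to a vertex of $W$. So projecting the oracle's
solution to $G$ gives a set $J\subseteq E\setminus Z$ that satisfies all demands, with
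\[ c'(J)\le\alpha\,\beta(1+\ln n)\,\opt. \]

\emph{Finding $J$ in part (b).} Build a tree whose root is the empty sequence. Its
other nodes are the sequences $(v_0,\dots,v_j)$ with $0\le j\le\ell$ in which each
$v_i$ is reachable from $v_{i-1}$ in $E\setminus Z$. The parent of a node is obtained
by deleting its last entry. The edge to the parent costs $0$ if $j=0$. Otherwise its
cost is the $c'$-distance from $v_{j-1}$ to $v_j$ in $E\setminus Z$. The group of a
demand $(A,W)$ consists of the sequences that start in $A$ and end in $W$.

The tree has height at most $\ell+1$ and size $n^{O(\ell)}$, and there are
$n^{O(k^3)}$ groups. Apply Fact~\ref{fact:height} to each $\Theta_s$ with specified
set $T_s$. By Lemma~\ref{lem:forest}, this gives a rooted subtree that meets all
groups and costs $O(\ell h^{1/\ell}\beta\log n)\opt$. Run the algorithm of
Fact~\ref{fact:gkr}, and replace the chosen edges by the corresponding shortest
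paths. The resulting set $J\subseteq E\setminus Z$ satisfies all demands, and
\[ \mathbb E[c'(J)]=O(k^3\beta\,\ell^2h^{1/\ell}\log^2n)\,\opt. \]
This bound holds for every outcome of the earlier steps.

\emph{Total cost.} There are $k$ steps. Each has at most
$2^{O(k^3\log k)}L^{(k-1)^2}\log n$ classes by Theorem~\ref{thm:partition}, and
$\beta=2^{O(k)}$. Summing the bounds on $c'(J)$ over all classes and steps gives (a)
and (b). The running times follow from the sizes of the instances above.
\end{proof}

\section{Consequences}

\begin{corollary}
For every fixed $k$, $k$-DST has a polynomial-time $(\log n)^{O(1)}$-approximation if
and only if DST has one.
\end{corollary}

\begin{proof}
One direction is Theorem~\ref{thm:main}(a). For the other, take a DST instance. For
each terminal $t$, add a new vertex $t'$ with one zero-cost arc from $t$ and $k-1$
zero-cost arcs from $r$. The $k$-DST instance with terminals $t'$ is equivalent to
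the given instance.
\end{proof}

\begin{corollary}
The bounds of Theorem~\ref{thm:main} also hold for:
\begin{enumerate}
\item[(i)] individual requirements $k_t\le k$ for the terminals;
\item[(ii)] internally vertex-disjoint paths from the root;
\item[(iii)] the $k$-edge-connected directed Steiner subgraph problem, which asks for
$k$ arc-disjoint paths between every ordered pair of terminals.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), use only the terminals with $k_t>\lambda$ in step $\lambda$. For (ii), split
each vertex $v$ into a zero-cost arc $v^{\rm in}v^{\rm out}$, and use the root
$r^{\rm out}$ and the terminals $t^{\rm in}$. For (iii), follow \cite{Lae16}: choose
one terminal as the root, and solve $k$-DST in $G$ and in the reverse of $G$. Both
optima are at most the optimum of (iii). The union of the two solutions is feasible
because $k$-arc-connectivity is transitive.
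\end{proof}

Part (iii) removes the shallowness hypothesis from the second theorem of
\cite{Lae16} as well, for fixed $k$. We leave open whether the exponent of $\log h$
in Theorem~\ref{thm:main} can be made independent of $k$, and whether $C_k$ can be
reduced to $2^{O(k)}$.

\end{document}
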